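# Hodge correlators and the anabelian geometry of real mixed Hodge structures

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a pointed hyperbolic curve is determined by its Hodge correlators, that is, by the real mixed Hodge structure on the Malcev Lie algebra of its fundamental group. More generally, every surjective morphism of real mixed Hodge Lie algebras from a pointed smooth variety to a pointed hyperbolic curve is induced by a unique morphism of varieties. No integral or rational structure is given, and the metabelian quotients suffice. This is an archimedean counterpart, for pointed curves, of Mochizuki's local pro-$p$ anabelian theorem.

**Contents**

1. Introduction
2. Review of mixed Hodge structures on fundamental groups
3. Twisted cocycles and the Hodge filtration
4. Curves of genus zero
5. Curves of positive genus
6. The anabelian theorem and some consequences

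## 1 Introduction

Goncharov's Hodge correlators are integrals attached to trees and to a punctured Riemann surface ([Gon19]). They describe the real mixed Hodge structure on the Malcev Lie algebra of the fundamental group, constructed by Morgan and Hain ([Mor78], [Hai87]). Equivalently, they describe the action of the Hodge Galois group on this Lie algebra. Kodani and Terashima extended the construction to graphs with loops ([KT24]). One of their motivations was the analogy with the action of an absolute Galois group on an étale fundamental group. In genus zero, the relations among correlators have been studied in [Mal20] and [KRS26]. Here we ask what the correlators determine.

On the Galois side the answer is given by anabelian geometry ([Nak90], [Tam97], [Moc99]). By Mochizuki's theorem, over a $p$-adic field the dominant morphisms from a smooth variety to a hyperbolic curve correspond to the open Galois-compatible outer homomorphisms of geometrically pro-$p$ fundamental groups.

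On the Hodge side, the closest results are the pointed Torelli theorems of Hain and Pulte ([Hai87], [Pul88]; see also [Kae01]). They recover a compact curve, and its base point up to a small ambiguity, from the *integral* mixed Hodge structure on $\mathbb Z\pi_1/J^3$, where $J$ is the augmentation ideal. They start from the lattice $H_1(\mathbb Z)$ and the classical Torelli theorem. Hodge correlators see only the real structure, and the real mixed Hodge structure on $\mathbb R\pi_1/J^3$ of a compact curve depends only on the genus. Real structures do carry some arithmetic information, such as local heights ([Bet17]). To our knowledge it was not known whether they determine the curve.

In the present article we show that they determine the curve and all dominant maps to it. Write $\mathfrak g(X,x)$ for the real Malcev Lie algebra of $\pi_1(X,x)$. For every smooth pointed variety $(X,x)$ and every pointed hyperbolic curve $(Y,y)$, we prove that the natural map

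$$
\left\{\begin{matrix}\text{non-constant morphisms}\\ (X,x)\to (Y,y)\end{matrix}\right\}\longrightarrow
\left\{\begin{matrix}\text{surjective morphisms } \mathfrak g(X,x)\to\mathfrak g(Y,y)\\ \text{of Lie algebras with real mixed Hodge structure}\end{matrix}\right\}
$$

is bijective, and that the same holds for the metabelian quotients (Theorem 6.1.1). In particular, a surjective morphism of these real Lie algebras which respects the Hodge and weight filtrations automatically respects the discrete fundamental groups.

The proof is by analytic continuation in the space of rank one local systems. A morphism of Malcev Lie algebras acts on twisted cohomology only in a formal neighbourhood of the trivial character. We restrict to the characters $\exp\int b$, with $b$ an antiholomorphic form. Compatibility with $\overline F$ makes the action polynomial in $b$, so that it extends to all $b$. Compatibility with $F$ then gives a map of Picard bundles. The lattice reappears as the zero set of a canonical section. The values of the map at the lattice points say that two measures on the Jacobian have the same Fourier coefficients, and this forces $X$ to map into $Y$. In genus zero a similar continuation produces the equation $f+w=1$ between two units.

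Deforming line bundles along antiholomorphic forms is the method of Green and Lazarsfeld ([GL91]), and reading a curve from its Picard bundles goes back to Mukai ([Muk81]). For a once-punctured elliptic curve, our continuation is the familiar fact that the generating series of Eisenstein–Kronecker numbers is a meromorphic function with poles on the lattice (cf. [BL94], [BK10]).

As applications, we show that Hodge correlators are complete invariants of pointed hyperbolic curves (Corollary 6.2.1) and that their unitary invariants separate the points of moduli space (Corollary 6.2.2). For given $X$ and $Y$, a finite nilpotent quotient is enough (Proposition 6.3.1). All our statements involve base points. We do not treat morphisms which are Hodge-compatible only up to inner automorphisms.

The article is arranged as follows. Section 2 recalls the Hodge theory we use. Section 3 describes the Hodge filtration on twisted cocycles by differential forms. Sections 4 and 5 treat maps between curves. Section 6 proves the main theorem and its consequences.

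### Notation

Varieties are smooth, connected and quasi-projective over $\mathbb C$. For a curve $Z$ we write $\overline Z$ for its smooth completion, $g_Z$ for the genus, and $D_Z=\overline Z\setminus Z$. The curve is *hyperbolic* if $2g_Z-2+|D_Z|>0$. The letter $\zeta$ denotes a local coordinate, and $K$ the canonical bundle of $\overline Z$.

Let $\Omega_Z=H^0(\overline Z,K(D_Z))$, and let $\Omega_{\overline Z}$ be the subspace of forms without poles. Their complex conjugates are $\overline\Omega_Z$ and $\overline\Omega_{\overline Z}$. Thus

$$F^1H^1(Z,\mathbb C)=\Omega_Z,\qquad H^1(Z,\mathbb C)=\Omega_Z\oplus\overline\Omega_{\overline Z},\qquad W_1H^1(Z,\mathbb C)=H^1(\overline Z,\mathbb C).$$

We write $\mathcal E^\bullet_Z$ for the complex of smooth forms on $\overline Z$ with logarithmic poles $d\zeta/\zeta$ along $D_Z$, and $\overline{\mathcal E}^\bullet_Z$ for its conjugate. The filtration $F^p$ on $\mathcal E_Z^\bullet$ consists of the forms with at least $p$ holomorphic differentials. The loop $\gamma\gamma'$ runs through $\gamma$ first.

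## 2 Review of mixed Hodge structures on fundamental groups

This section collects the known results that we use, and two simple consequences.

### 2.1 The Malcev Lie algebra

Let $(Z,z)$ be a pointed variety. Let $\mathfrak g_Z=\mathfrak g(Z,z)$, and let $\mathfrak m_Z$ be its quotient by the closure of the second derived subalgebra. Let $\mathcal O_Z$ be the algebra of regular functions on the complex pro-unipotent group with Lie algebra $\mathfrak g_Z\otimes\mathbb C$. We use the following facts ([Mor78], [Hai87], [Del71]).

**(H1)** The Lie algebras $\mathfrak g_Z$ and $\mathfrak m_Z$ carry real pro-mixed Hodge structures, compatible with brackets and functorial for pointed morphisms. Their abelianization is $H_1(Z,\mathbb R)$, of weights $-1$ and $-2$. Dually, $\mathcal O_Z$ is a union of mixed Hodge structures, and $H^1(Z,\mathbb C)$ is a substructure.

**(H2)** Let $Z$ be a curve. A closed element of the bar construction of $\mathcal E_Z^\bullet$, made of $1$-forms, defines an element of $\mathcal O_Z$ by iterated integration. This element lies in $F^p\mathcal O_Z$ if every term contains at least $p$ forms of type $(1,0)$.

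**(H3)** The complex $\mathcal E^\bullet_Z$ computes $H^\bullet(Z,\mathbb C)$, and its differential is strict for $F$. In particular, an exact element of $\mathcal E_Z^2$ is the differential of an element of $\mathcal E^{1,0}_Z$.

A *Hodge morphism* $\phi:\mathfrak g_X\to\mathfrak g_Y$, or $\phi:\mathfrak m_X\to\mathfrak m_Y$, is a continuous homomorphism of real Lie algebras which is a morphism of mixed Hodge structures. We always write

$$\psi:H^1(Y,\mathbb C)\to H^1(X,\mathbb C)$$

for the transpose of its abelianization. Then $\phi$ is surjective if and only if $\psi$ is injective. For curves, $\psi$ commutes with conjugation and maps $\Omega_Y$ to $\Omega_X$ and $\Omega_{\overline Y}$ to $\Omega_{\overline X}$.

**Lemma 2.1.1.** *Two Hodge morphisms which are congruent modulo $W_{-3}$ are equal.*

*Proof.* The functor $\mathrm{gr}^W$ is exact. Hence the associated graded of the source has abelianization $\mathrm{gr}^WH_1(X)$, and so it is generated in weights $-1$ and $-2$. The two morphisms therefore agree on $\mathrm{gr}^W$, and $\mathrm{gr}^W$ is faithful. ∎

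**Lemma 2.1.2.** *Let $Y$ be a hyperbolic curve, and let $j:X^\circ\to X$ be a Zariski open subset containing $x$. Let $f:(X^\circ,x)\to(Y,y)$ be a morphism such that $f_*:\mathfrak m_{X^\circ}\to\mathfrak m_Y$ factors through $j_*$. If $h$ is a holomorphic map from a disc to $X$ with $h^{-1}(X\setminus X^\circ)=\{0\}$, then $f\circ h$ extends to a holomorphic map from the disc to $Y$.*

*Proof.* Since $f$ is rational, $f\circ h$ extends to a map to $\overline Y$. Suppose that $0$ goes to a puncture. A small circle around $0$ is null-homotopic in $X$, and it is mapped to a positive power of a loop around that puncture. But the logarithm of such a loop is nonzero in $\mathfrak m_Y$. Indeed, it is nonzero in $H_1(Y)$ if $|D_Y|\ge2$, and it represents the intersection class in $\Lambda^2H_1(Y)$ if $|D_Y|=1$. ∎

### 2.2 Hodge correlators

Let $C$ be a compact Riemann surface, $S=S^*\sqcup\{s_0\}$ a finite subset, and $v_0$ a nonzero tangent vector at $s_0$. The associated graded $\mathrm{gr}^W\mathfrak g(C\setminus S,v_0)$ is the free Lie algebra on $H_1(C)$ and generators $X_s$ for $s\in S^*$. The loop around $s_0$ has class

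$$X_{s_0}=\sum_i[p_i,q_i]-\sum_{s\in S^*}X_s,$$

where $p_i,q_i$ is a symplectic basis.

The Hodge correlators assign a number to each cyclic word in $\Omega_C\oplus\overline\Omega_C\oplus\mathbb C[S^*]$. Using the intersection form, one assembles them into a derivation $\mathbf G$ of this free Lie algebra, the Green operator. Goncharov attaches a real mixed Hodge structure, functorially and compatibly with tensor products, to a real Hodge structure equipped with such an operator.

**Theorem 2.2.1** ([Gon19]; see [KT24, §2.4]). *The real mixed Hodge structure attached to $\mathbf G$ is the standard one on $\mathfrak g(C\setminus S,v_0)$.*

We use this theorem only in Section 6.2.

## 3 Twisted cocycles and the Hodge filtration

Here we translate a Hodge morphism into statements about differential forms.

### 3.1 Twisted cocycles

Let $(Z,z)$ be a pointed curve and $V$ a finite-dimensional complex vector space. Let $R=\prod_kS^kV^\vee$ be the ring of formal functions at the origin of $V$, with maximal ideal $\mathfrak a$. Let $\alpha$ be a linear map from $V$ to closed $1$-forms on $Z$, regarded as a form with coefficients in $R$. Put $\chi(\gamma)=\exp\int_\gamma\alpha$.

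A *cocycle* is a map $c=\sum_kc_k:\pi_1(Z,z)\to R$ such that

$$c(\gamma\gamma')=c(\gamma)+\chi(\gamma)c(\gamma').$$

Cocycles form an $R$-module, which depends only on the cohomology class of $\alpha$. A $1$-form $\eta=\sum_k\eta_k$ with coefficients in $R$ is *$\alpha$-closed* if $d\eta+\alpha\wedge\eta=0$. It then defines a cocycle

$$c_\eta(\gamma)=\int_\gamma\exp\Big(\int_z\alpha\Big)\,\eta. \tag{3.1.1}$$

We have $c_\alpha=\chi-1$. Moreover, $c_\eta=0$ if and only if $\eta=(d+\alpha)u$ for a function $u$ with $u(z)=0$. The same definitions apply modulo $\mathfrak a^k$, and at a single point of $V$. If $\eta$ is a polynomial on $V$, then $c_\eta(\gamma)$ is an entire function on $V$.

The matrices $\begin{pmatrix}\chi&c\\0&1\end{pmatrix}$ form a representation of $\pi_1(Z,z)$ in a metabelian pro-unipotent group. Hence $c$ extends to $\exp\mathfrak m_Z$, and $c_k\in\mathcal O_Z\otimes S^kV^\vee$.

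Consequently a Hodge morphism $\phi:\mathfrak m_X\to\mathfrak m_Y$ induces an $R$-linear map $c\mapsto\phi^*c=c\circ\phi$, from cocycles on $Y$ for $\alpha$ to cocycles on $X$ for $\psi\alpha$. It sends $\chi-1$ to $\chi-1$, and it respects the filtrations $F$ and $\overline F$ on each coefficient $c_k$.

### 3.2 The Hodge filtration on cocycles

**Lemma 3.2.1.** *Let $m\in\{0,1\}$ and $p\in\mathbb Z$, and suppose that $\alpha$ takes values in $F^m\mathcal E^1_Z$. The following conditions on a cocycle $c$ are equivalent.*

1. *$c_k\in F^{p+mk}\mathcal O_Z\otimes S^kV^\vee$ for all $k$.*
2. *$c=c_\eta$ for an $\alpha$-closed form $\eta$ with $\eta_k\in F^{p+mk}\mathcal E^1_Z\otimes S^kV^\vee$ for all $k$.*

*The conjugate statement, for $\overline F$ and $\overline{\mathcal E}_Z$, also holds.*

*Proof.* The term of degree $k$ in (3.1.1) is the sum over $j$ of the iterated integrals $\int\alpha\cdots\alpha\,\eta_{k-j}$, with $j$ factors $\alpha$. So (2) implies (1) by (H2).

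Assume (1). Suppose that $\eta_0,\dots,\eta_{k-1}$ have been found, so that their sum is $\alpha$-closed and represents $c$ modulo $\mathfrak a^k$. The $2$-form $\alpha\wedge\eta_{k-1}$ represents the obstruction to lifting the resulting class from $H^1(Z,R/\mathfrak a^k)$ to $H^1(Z,R/\mathfrak a^{k+1})$, with coefficients twisted by $\chi$. Since $c$ provides a lift, this form is exact. It lies in $F^{p+mk}$, so by (H3) it equals $-d\eta_k$ with $\eta_k\in F^{p+mk}$. For $k=0$ we start with $\eta_0=0$.

Modulo $\mathfrak a^{k+1}$, the difference between $c$ and the cocycle of $\eta_0+\dots+\eta_k$ is a homomorphism, that is, an element

$$\kappa\in H^1(Z,\mathbb C)\otimes S^kV^\vee. \tag{3.2.1}$$

By (1) and (H2), $\kappa$ lies in $F^{p+mk}$. We add to $\eta_k$ a closed form in $F^{p+mk}$ representing $\kappa$. This completes the inductive step. ∎

Taking $m=p=0$, we see that every cocycle is represented by a logarithmic form.

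Suppose now that $\alpha$ takes values in $\Omega_Z$. We call a cocycle *polynomial* if it is $c_\eta$ for a polynomial $\eta$ with values in $\mathcal E^1_Z$. If $\alpha$ takes values in $\overline\Omega_Z$, we use the same word with $\overline{\mathcal E}^1_Z$ in place of $\mathcal E_Z^1$.

**Corollary 3.2.2.** *Let $\phi:\mathfrak m_X\to\mathfrak m_Y$ be a Hodge morphism between pointed curves, and let $\alpha$ take values in $\Omega_Y$. Then $\phi^*$ sends polynomial cocycles to polynomial cocycles, and $\phi^*c_\omega=c_{\psi\omega}$ for $\omega\in\Omega_Y$. The same holds with $\overline\Omega_Y$ in place of $\Omega_Y$.*

*Proof.* Apply Lemma 3.2.1 with $m=1$. Since $F^2\mathcal E^1=0$, the polynomial cocycles are exactly those which satisfy condition (1) for some $p$. For $p=1$, condition (2) says that $\eta=\eta_0$ is a closed logarithmic $(1,0)$-form. Such a form is determined by its class $c_0$. ∎

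## 4 Curves of genus zero

In this section $X$ is a curve, $Y$ is a hyperbolic curve of genus zero, and $\phi:\mathfrak m_X\to\mathfrak m_Y$ is a surjective Hodge morphism.

### 4.1 Three punctures

**Proposition 4.1.1.** *If $Y=\mathbb P^1\setminus\{0,1,\infty\}$, there is a morphism $f:(X,x)\to(Y,y)$ with $f^*=\psi$.*

*Proof.* Let $\zeta$ be the affine coordinate. Put

$$\omega_0=\frac{d\zeta}{\zeta},\qquad \omega_1=\frac{d\zeta}{\zeta-1},\qquad \eta_i=\psi\omega_i,\qquad F_i=\exp\int_x\eta_i,$$

and let $\chi_i$ be the monodromy character of $F_i$. We take $V=\mathbb C^2$ with coordinates $(s,t)$, and $\alpha=s\omega_0+t\omega_1$.

The form $\alpha'=-s\overline\omega_0-t\overline\omega_1$ is cohomologous to $\alpha$. Let $c'_0,c'_1$ be the cocycles of $\overline\omega_0,\overline\omega_1$, computed with $\alpha'$. By Corollary 3.2.2, the cocycles $\phi^*c'_i$ are entire functions of $(s,t)$.

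Let $\gamma_0,\gamma_1$ be the standard free generators of $\pi_1(Y,y)$, and put $\Delta=\det(c'_i(\gamma_j))$. We claim that $\Delta(1,t)\neq0$ for $t\notin\mathbb Z$. At such a point, the span of $c'_0$ and $c'_1$ contains $c_{\alpha'}=\chi-1$, which vanishes on $\gamma_0$ but not on $\gamma_1$. On the other hand, $c'_1(\gamma_0)$ is the integral around $0$ of an antiholomorphic form with a simple pole, so it is nonzero. This proves the claim.

For $s=1$ and $t\ne0,-1$, the form $\exp(\int_y\alpha)\,\omega_1$ has the primitive

$$\frac1y\Big(\frac{1-\zeta}{1-y}\Big)^t\Big(\frac1t-\frac{1-\zeta}{t+1}\Big). \tag{4.1.1}$$

Hence the entire cocycle

$$c=y\,t(t+1)\,c_{\omega_1}-(1+yt)(\chi-1)$$

vanishes on the line $s=1$. By Cramer's rule, $\Delta c=A_0c'_0+A_1c'_1$, where $A_0,A_1$ are entire functions vanishing on this line.

Apply $\phi^*$. We obtain $\Delta\,\phi^*c=A_0\phi^*c'_0+A_1\phi^*c'_1$, first as formal series and then everywhere, since all terms are entire. So $\phi^*c$ vanishes on the line $s=1$. By Corollary 3.2.2, this says that

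$$y\,t(t+1)\int_\gamma F_0F_1^t\,\eta_1=(1+yt)\big(\chi_0(\gamma)\chi_1(\gamma)^t-1\big) \tag{4.1.2}$$

for all $t\in\mathbb C$ and $\gamma\in\pi_1(X,x)$. Here $\chi_1(\gamma)^t$ means $\exp(t\int_\gamma\eta_1)$.

Setting $t=0$ gives $\chi_0=1$. Setting $t=-1$ then gives $\chi_1=1$, because $y\neq1$. Thus $f=yF_0$ and $w=(1-y)F_1$ are single-valued. Their logarithmic derivatives lie in $\Omega_X$, so they are regular units on $X$.

The computation (4.1.1), with $w$ in place of $1-\zeta$, shows that (4.1.2) remains true when $yF_0$ is replaced by $1-w$. Subtracting, we get

$$\int_\gamma(f+w-1)\,F_1^t\,\frac{dw}w=0\qquad(t\in\mathbb C). \tag{4.1.3}$$

Since $\psi$ is injective, $w$ is not constant. Choose a zero of $w$ on $\overline X$, and a local coordinate $\xi$ there with $w=\xi^k$. Take $t=-j/k$ with $j\in\mathbb Z$, and let $\gamma$ be a small circle around the zero, joined to $x$ by a path. Then (4.1.3) says that the $j$-th Laurent coefficient of $f+w-1$ vanishes.

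Hence $f+w=1$. So $f$ maps $X$ to $Y$, with $f(x)=y$ and $f^*\omega_i=\eta_i$. ∎

### 4.2 Any number of punctures

**Proposition 4.2.1.** *For every hyperbolic $Y$ of genus zero, $\phi$ is induced by a morphism $(X,x)\to(Y,y)$.*

*Proof.* Write $Y=\mathbb C\setminus\{a_1,\dots,a_n\}$ with $n\ge2$, and put

$$f_i=a_i+(y-a_i)\exp\int_x\psi\Big(\frac{d\zeta}{\zeta-a_i}\Big).$$

For $i\neq j$, apply Proposition 4.1.1 to the composite of $\phi$ with the map induced by $Y\subset\mathbb C\setminus\{a_i,a_j\}$. The resulting morphism equals both $f_i$ and $f_j$. So all the $f_i$ are the same morphism $f:X\to Y$, and $f^*=\psi$.

Since $H_1(Y)$ has weight $-2$, the derived algebra of $\mathfrak m_Y$ lies in $W_{-4}$. Lemma 2.1.1 gives $f_*=\phi$. ∎

## 5 Curves of positive genus

In this section $X$ is a curve, $Y$ is a hyperbolic curve with $g_Y\geq1$, and $\phi:\mathfrak m_X\to\mathfrak m_Y$ is a surjective Hodge morphism. We take $V=\overline\Omega_{\overline Y}$ and the tautological form $\alpha=b$. On $X$ we use $\psi b$, and also denote it by $b$. The pair $(Z,z)$ stands for either $(X,x)$ or $(Y,y)$.

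### 5.1 A Picard bundle

Let $L_b$ be the trivial smooth line bundle on $\overline Z$ with the holomorphic structure $\bar\partial+b$. Put

$$T_Z(b)=H^0\big(\overline Z,K(z)\otimes L_{-b}\big).$$

Its elements are the $(1,0)$-forms $\vartheta$ which satisfy $\bar\partial\vartheta=b\wedge\vartheta$ away from $z$ and have at most a simple pole at $z$. By Riemann–Roch, the corresponding $H^1$ vanishes and $\dim T_Z(b)=g_Z$ for every $b$. By Grauert's theorem these spaces form a holomorphic vector bundle on $V$. We denote the dual bundle by $E_Z$.

Let $\vartheta$ be a meromorphic section of $K\otimes L_{-b}$ whose poles are simple and lie in $Z$. Then $\vartheta\wedge(d+b)u=-d(u\vartheta)$ away from the poles. Suppose that $u$ is smooth on $Z$ and that $(d+b)u=O(1/|\zeta|)$ at the punctures. Then $u$ grows at most logarithmically, and Stokes' theorem gives

$$\int_Z\vartheta\wedge(d+b)u=2\pi i\sum_pu(p)\operatorname{Res}_p\vartheta. \tag{5.1.1}$$

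For a $b$-closed form $\eta$ in $\mathcal E^1_Z$ or $\overline{\mathcal E}^1_Z$, we define

$$q_Z(c_\eta)(\vartheta)=\int_Z\vartheta\wedge\eta\qquad(\vartheta\in T_Z(b)).$$

By (5.1.1), this depends only on the cocycle $c_\eta$. The definition makes sense at a point of $V$, modulo $\mathfrak a^k$, and over $R$. Thus $q_Z$ is an $R$-linear map from cocycles to formal sections of $E_Z$ at the origin. It sends polynomial cocycles to holomorphic sections defined on all of $V$.

**Lemma 5.1.1.** *We have $q_Z(c)=0$ if and only if all coefficients $c_k$ lie in $F^1$. In particular, $q_Y(c)=0$ implies $q_X(\phi^*c)=0$.*

*Proof.* If all $c_k$ lie in $F^1$, then by Lemma 3.2.1 with $m=0$ and $p=1$, the cocycle $c$ is represented by a $(1,0)$-form. So $q_Z(c)=0$.

Conversely, assume $q_Z(c)=0$ and run the induction in the proof of that lemma. Condition (1) was used only to show that the class $\kappa$ in (3.2.1) lies in $F^1$. The forms already constructed have type $(1,0)$, so the term of degree $k$ in $q_Z(c)=0$ gives $\int\omega\wedge\kappa=0$ for all $\omega\in T_Z(0)=\Omega_{\overline Z}$. Hence $\kappa$ has no component in $\overline\Omega_{\overline Z}$, that is, $\kappa\in F^1$. ∎

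Consider the section $r_Z=q_Z(\chi-1)$. By (5.1.1) with $u=1$,

$$r_Z(b)(\vartheta)=\int_Z\vartheta\wedge b=2\pi i\operatorname{Res}_z\vartheta. \tag{5.1.2}$$

Let $\Lambda_Z$ be the lattice of harmonic forms on $\overline Z$ with periods in $2\pi i\mathbb Z$. For $\lambda\in\Lambda_Z$, put $e_\lambda=\exp\int_z\lambda$. This is a function of modulus one on $\overline Z$, and multiplication by it maps $T_Z(b)$ onto $T_Z(b+\lambda^{0,1})$. We identify $E_Z(\lambda^{0,1})$ with $\overline\Omega_{\overline Z}$, by sending $\beta$ to the functional

$$e_\lambda\omega\longmapsto\int_Z\omega\wedge\beta\qquad(\omega\in\Omega_{\overline Z}). \tag{5.1.3}$$

**Lemma 5.1.2.** *The section $r_Z$ vanishes at $b$ if and only if $b=\lambda^{0,1}$ for some $\lambda\in\Lambda_Z$. At such a point, its derivative in a direction $\beta$ is $\beta$, under (5.1.3).*

*Proof.* By (5.1.2), $r_Z(b)=0$ if and only if $h^0(K\otimes L_{-b})=g_Z$. This holds if and only if $L_b$ is trivial, which gives the first assertion.

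Since $e_\lambda(z)=1$, formula (5.1.2) also gives $r_Z(\lambda^{0,1}+\beta)(e_\lambda\vartheta)=\int\vartheta\wedge\beta$ for $\vartheta\in T_Z(\beta)$. This gives the second assertion. ∎

### 5.2 Analytic continuation

We first construct enough polynomial cocycles on $Y$. For a smooth $(1,0)$-form $\sigma$ on $\overline Y$, put $\ell_\sigma(b)=\int b\wedge\sigma$.

**Lemma 5.2.1.** *Let $\sigma(b)$ be a polynomial with values in the smooth $(1,0)$-forms on $\overline Y$. If $Y$ is compact, assume that $\int b\wedge\sigma(b)=0$ for all $b$. Then there is a polynomial $\theta(b)$ with values in $\overline{\mathcal E}^{0,1}_Y$ such that $\sigma+\theta$ is $b$-closed. If $\sigma$ is homogeneous of degree $k$ with values in $\Omega_{\overline Y}$, we can take $\theta$ homogeneous of degree $k+1$.*

*Proof.* We must solve $\partial\theta=-(\bar\partial+b)\sigma$. Each coefficient of the right-hand side is exact on $Y$: either $H^2(Y)=0$, or the integral of the coefficient vanishes. Apply the conjugate of (H3) to each coefficient. ∎

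**Lemma 5.2.2.** *Let $b_0\in V$. If $Y$ is compact, assume that $L_{b_0}$ is nontrivial. Then the values at $b_0$ of the sections $q_Y(c)$, with $c$ polynomial, span $E_Y(b_0)$.*

*Proof.* Let $0\neq\vartheta\in T_Y(b_0)$. Choose a smooth $(0,1)$-form $\beta$, supported in a small disc in $Y$, with $\int\vartheta\wedge\beta\ne0$. Our assumption gives $H^1(K(D_Y)\otimes L_{b_0})=0$. So there is $\sigma\in\mathcal E^{1,0}_Y$ with $(\bar\partial+b_0)\sigma=-\partial\beta$, and then $\sigma+\beta$ is $b_0$-closed.

Near a puncture, $e^{\int b_0}\sigma$ is meromorphic with at most a simple pole, say of residue $\rho$. We subtract $(d+b_0)u$, where $u$ is $\rho\,e^{-\int b_0}\log|\zeta|^2$ times a cut-off function. Doing this at every puncture gives a $b_0$-closed form $\sigma_0+\theta_0\in\overline{\mathcal E}^1_Y$, with $\sigma_0$ smooth of type $(1,0)$ and $\theta_0$ of type $(0,1)$. By (5.1.1), it still pairs nontrivially with $\vartheta$.

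It remains to extend this form to a polynomial family. If $Y$ is not compact, put $\sigma(b)=\sigma_0$. If $Y$ is compact, then $b_0\ne0$, and integrating the closedness equation gives $\ell_{\sigma_0}(b_0)=0$. In this case choose $\omega\in\Omega_{\overline Y}$ with $\ell_\omega(b_0)=1$, and put

$$\sigma(b)=\ell_\omega(b)\sigma_0-\ell_{\sigma_0}(b)\omega.$$

In both cases $\sigma(b_0)=\sigma_0$, and Lemma 5.2.1 provides $\theta(b)$. The difference $\theta_0-\theta(b_0)$ is $\partial$-closed, so we may add it to $\theta(b)$. ∎

**Proposition 5.2.3.** *There is a holomorphic map of vector bundles $\Phi:E_Y\to E_X$, defined on all of $V$, such that*

$$\Phi\,q_Y(c)=q_X(\phi^*c) \tag{5.2.1}$$

*for every polynomial cocycle $c$.*

*Proof.* By Corollary 3.2.2, $\phi^*c$ is polynomial. So $q_Y(c)$ and $q_X(\phi^*c)$ are holomorphic sections on $V$.

Let $b_0$ be as in Lemma 5.2.2. Choose polynomial cocycles $c^1,\dots,c^{g_Y}$ such that the $q_Y(c^i)$ form a basis at $b_0$. Define a meromorphic map $\Phi$ by imposing (5.2.1) for the $c^i$. It is holomorphic near $b_0$.

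Let $c$ be any polynomial cocycle. The line bundle $\det E_Y$ is trivial on $V$, so Cramer's rule gives entire functions $\Delta\not\equiv0$ and $A_i$ such that

$$\Delta\,q_Y(c)=\sum_iA_i\,q_Y(c^i).$$

Expand these functions at the origin. The formal cocycle $\Delta c-\sum A_ic^i$ is killed by $q_Y$. By Lemma 5.1.1,

$$\Delta\,q_X(\phi^*c)=\sum_iA_i\,q_X(\phi^*c^i)$$

holds formally at the origin, and hence on all of $V$. Thus (5.2.1) holds for $c$.

In particular, $\Phi$ does not depend on the choices, and it is holomorphic at every point allowed in Lemma 5.2.2. The remaining points occur only if $Y$ is compact. They then form a discrete subset of $V$, and $\dim V=g_Y\geq2$. Hartogs' theorem finishes the proof. ∎

### 5.3 The lattice and the curve

**Proposition 5.3.1.** *There is a morphism $f:\overline X\to\overline Y$ with $f(x)=y$ and $f^*=\psi$ on $H^1(\overline Y,\mathbb C)$.*

*Proof.* Applying (5.2.1) to $\chi-1$ gives $\Phi\,r_Y=r_X$. Let $\lambda\in\Lambda_Y$. By Lemma 5.1.2, $\psi\lambda^{0,1}$ is the $(0,1)$-part of an element of $\Lambda_X$. A purely imaginary harmonic form is determined by its $(0,1)$-part, so

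$$\psi\Lambda_Y\subset\Lambda_X.$$

Let $J_Y=\Omega_{\overline Y}^\vee/H_1(\overline Y,\mathbb Z)$ be the Jacobian, and embed $\overline Y$ in it using the base point $y$. The inclusion of lattices shows that

$$f:\overline X\to J_Y,\qquad f(p)=\Big(\omega\mapsto\int_x^p\psi\omega\Big),$$

is well defined. The functions $e_\lambda$, for $\lambda\in\Lambda_Y$, are the restrictions of the characters of the compact torus $J_Y$. We denote these characters by the same letters. Then $e_\lambda\circ f=e_{\psi\lambda}$.

Differentiate $\Phi\,r_Y=r_X$ at $\lambda^{0,1}$, where both sections vanish. Lemma 5.1.2 gives

$$\Phi(\lambda^{0,1})=\psi \tag{5.3.1}$$

under the identifications (5.1.3).

Fix $0\ne\omega\in\Omega_{\overline Y}$. Under (5.1.3), the value of $q_Y(c_{\overline\omega})$ at $\lambda^{0,1}$ is the form $\beta_\lambda\in V$ determined by

$$\int_Y\omega'\wedge\beta_\lambda=\int_Ye_\lambda\,\omega'\wedge\overline\omega\qquad(\omega'\in\Omega_{\overline Y}).$$

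By Corollary 3.2.2, (5.2.1) and (5.3.1), the value of $q_X(c_{\psi\overline\omega})$ at the same point is $\psi\beta_\lambda$. Evaluating this functional on $e_{\psi\lambda}\,\psi\omega$, we find

$$\int_Xe_{\psi\lambda}\,\psi\omega\wedge\overline{\psi\omega}=\int_X\psi\omega\wedge\psi\beta_\lambda.$$

Choose $\omega'\in\Omega_{\overline Y}$ such that $\int_X\psi\omega\wedge\psi\beta=\int_Y\omega'\wedge\beta$ for all $\beta\in V$. This form does not depend on $\lambda$. We obtain

$$\int_X(e_\lambda\circ f)\,\psi\omega\wedge\overline{\psi\omega}=\int_Ye_\lambda\,\omega'\wedge\overline\omega\qquad(\lambda\in\Lambda_Y). \tag{5.3.2}$$

A finite measure on a torus is determined by its Fourier coefficients. So the direct image under $f$ of the measure $i\,\psi\omega\wedge\overline{\psi\omega}$ is supported on $\overline Y$. This measure is positive on every nonempty open subset of $\overline X$, because $\psi\omega\neq0$. Hence $f(\overline X)\subset\overline Y$. The remaining assertions follow from the definition of $f$. ∎

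### 5.4 The punctures

The map $f$ has been constructed without reference to the punctures. To compare it with $\phi$, we need two lemmas.

**Lemma 5.4.1.** *Let $Z$ be a Zariski open subset of $\overline X$ containing $z=x$. A polynomial cocycle $c$ on $Z$ with $q_Z(c)=0$ is zero.*

*Proof.* Write $c=c_\eta$ with $\eta$ polynomial. Let $\theta$ be the $(0,1)$-part of $\eta$, and let $N$ bound its degree. The hypothesis says that $\int\vartheta\wedge\theta(b)=0$ for all $b\in V$ and $\vartheta\in T_Z(b)$.

By Serre duality, the integrable form $\theta(b)$ equals $(\bar\partial+b)u_b$ for a distribution $u_b$ on $\overline Z$. This distribution is smooth on $Z$. As in (5.1.1),

$$\int\vartheta\wedge\theta(b)=2\pi i\sum_pu_b(p)\operatorname{Res}_p\vartheta \tag{5.4.1}$$

for every meromorphic section $\vartheta$ of $K\otimes L_{-b}$ whose poles are simple and lie in $Z$.

If $L_b$ is nontrivial, some $\vartheta\in T_Z(b)$ has a nonzero residue at $z$, so $u_b(z)=0$. If $L_b$ is trivial, we arrange $u_b(z)=0$ by adding a holomorphic section of $L_b$. In both cases $u_b$ is now unique.

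Fix $p\in Z\setminus\{z\}$. The spaces $H^0(K(z+p)\otimes L_{-b})$ form a holomorphic vector bundle on $V$, on which $\operatorname{Res}_p$ is a nowhere vanishing functional. By (5.4.1), $b\mapsto u_b(p)$ is entire.

We claim that it has polynomial growth. The $(0,1)$-parts of $\Lambda_Y$ form a cocompact lattice in $V$. Cover a compact fundamental domain by finitely many local sections $\vartheta(b)$ with residue $1$ at $p$. At the point $b+\lambda^{0,1}$, use the section $e_{\psi\lambda}\vartheta(b)$ in (5.4.1). Since $|e_{\psi\lambda}|=1$, we get

$$|u_b(p)|\le C_p(1+|b|)^N\qquad(b\in V).$$

By Liouville's theorem, $u_b(p)$ is a polynomial in $b$ of degree at most $N$. By interpolation, its coefficients are smooth functions on $Z$.

Now $\sigma=\eta-(d+b)u$ is a polynomial with values in $(1,0)$-forms, and $(\bar\partial+b)\sigma=0$. Its homogeneous part of highest degree satisfies $b\wedge\sigma_{\rm top}(b)=0$. A nonzero $b$ has only isolated zeros, so $\sigma=0$. Thus $\eta=(d+b)u$ with $u(z)=0$, and $c=0$. ∎

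**Lemma 5.4.2.** *Let $\delta$ be a real point of $\exp\mathfrak m_Y$ on which all polynomial cocycles vanish. Then $\log\delta\in W_{-3}$.*

*Proof.* The constant terms of the cocycles $c_{\overline\omega}$, for $\omega\in\Omega_Y$, span $\overline\Omega_Y$. Since $\delta$ is real and $H^1(Y,\mathbb C)=\Omega_Y+\overline\Omega_Y$, the image of $\delta$ in $H_1(Y)$ is zero.

Let $\tau\in\Lambda^2H_1(Y,\mathbb R)$ represent $\log\delta$ modulo the third term of the lower central series, which lies in $W_{-3}$. We view $\tau$ as an alternating form on $H^1(Y,\mathbb C)$. Every cocycle satisfies

$$c(\gamma\gamma'\gamma^{-1}\gamma'^{-1})=(\chi(\gamma)-1)c(\gamma')-(\chi(\gamma')-1)c(\gamma).$$

So if the lowest term of $c$ is $\xi\in H^1(Y,\mathbb C)\otimes S^kV^\vee$, then the term of degree $k+1$ in $c(\delta)$ is $\tau(b,\xi(b))$. Taking $c=c_{\overline\omega}$ gives $\tau(V,\overline\Omega_Y)=0$.

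Suppose that $Y$ is not compact. Lemma 5.2.1, applied to a constant $\sigma\in\Omega_{\overline Y}$, gives $\tau(V,\Omega_{\overline Y})=0$. So $V$ lies in the radical of $\tau$. Since $\tau$ is real, the radical contains $W_1H^1(Y)$. Thus $\tau\in\Lambda^2W_{-2}H_1(Y)$, which has weight $-4$.

Suppose that $Y$ is compact. Apply Lemma 5.2.1 to $\sigma=\ell_\omega\omega'-\ell_{\omega'}\omega$, where $\omega,\omega'\in\Omega_Y$. We get

$$\ell_\omega(b)\,\tau(b,\omega')=\ell_{\omega'}(b)\,\tau(b,\omega).$$

Since $g_Y\ge2$, it follows that $\tau(b,\omega)=\kappa\,\ell_\omega(b)$ for a constant $\kappa$. The form $\tau$ vanishes on $V\times V$ and, being real, on $\overline V\times\overline V$. Hence $\tau$ is a multiple of the intersection class. This class is zero modulo the third term of the lower central series. ∎

**Proposition 5.4.3.** *The map $f$ of Proposition 5.3.1 sends $X$ into $Y$, and $f_*=\phi$.*

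*Proof.* Let $X^\circ=X\cap f^{-1}(Y)$, with inclusion $j:X^\circ\to X$. Consider the two Hodge morphisms $\phi'=\phi j_*$ and $f_*$ from $\mathfrak m_{X^\circ}$ to $\mathfrak m_Y$. They induce the same map on $H^1(\overline Y)$.

Proposition 5.2.3 attaches a bundle map to each of them. By Corollary 3.2.2, the two bundle maps agree on the sections $q_Y(c_{\overline\omega})$ with $\omega\in\Omega_{\overline Y}$. These sections span $E_Y$ near the origin, so the bundle maps are equal.

Hence, for every polynomial cocycle $c$, the polynomial cocycle $\phi'^*c-f^*c$ is killed by $q_{X^\circ}$. It is zero by Lemma 5.4.1.

Therefore, for $\gamma\in\pi_1(X^\circ,x)$, all polynomial cocycles vanish on $\phi'(\gamma)f_*(\gamma)^{-1}$. By Lemma 5.4.2, $\phi'$ and $f_*$ are congruent modulo $W_{-3}$. By Lemma 2.1.1, they are equal. Finally, Lemma 2.1.2 shows that no point of $X$ is sent to a puncture of $Y$, so $X^\circ=X$. ∎

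## 6 The anabelian theorem and some consequences

We now allow a source of any dimension, and then return to Hodge correlators.

### 6.1 The main theorem

**Theorem 6.1.1.** *Let $(X,x)$ be a pointed variety and $(Y,y)$ a pointed hyperbolic curve. The natural maps give bijections between the following sets:*

1. *non-constant morphisms $(X,x)\to(Y,y)$;*
2. *surjective Hodge morphisms $\mathfrak g(X,x)\to\mathfrak g(Y,y)$;*
3. *surjective Hodge morphisms $\mathfrak m(X,x)\to\mathfrak m(Y,y)$.*

*Proof.* A non-constant morphism is injective on $H^1$, so it gives an element of (2). The map from (2) to (3) is injective by Lemma 2.1.1, since the second derived subalgebra lies in $W_{-4}$.

Let $A_Y=\Omega_Y^\vee/H_1(Y,\mathbb Z)$ be the generalized Jacobian. Integration from $y$ embeds $Y$ in $A_Y$ as a locally closed subvariety. So a pointed morphism to $Y$ is determined by its effect on $H^1$, and the map from (1) to (3) is injective.

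It remains to show that every $\phi$ in (3) comes from (1). If $X$ is a curve, this is Proposition 4.2.1 or Proposition 5.4.3.

Suppose that $\dim X\ge2$. Embed $X$ in projective space by a sufficiently ample linear system. A general one-dimensional linear section $C$ through $x$ is a smooth connected curve, and $\pi_1(C,x)\to\pi_1(X,x)$ is surjective. This is the Lefschetz theorem [GM88, Part II, §1.2], applied to the projection of $X\setminus\{x\}$ from $x$. These curves cover a dense subset of $X$.

On each such curve, $\phi$ is induced by a morphism $f_C:(C,x)\to(Y,y)$. In particular, $\phi$ maps $H_1(X,\mathbb Z)$ to $H_1(Y,\mathbb Z)$. It therefore defines an algebraic homomorphism from the generalized Albanese variety of $X$ to $A_Y$ ([Del74, §10.1]). Composing with the Albanese map based at $x$, we obtain a morphism $f:X\to A_Y$ which restricts to $f_C$ on each $C$.

Thus $f(X)$ lies in the closure of $Y$, and $X^\circ=f^{-1}(Y)$ is a Zariski open neighbourhood of $x$. Let $j$ be its inclusion. Choose $C$ general enough that $\pi_1(C\cap X^\circ)$ surjects onto $\pi_1(X^\circ)$. We then see that $f_*=\phi j_*$.

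Every point of $X\setminus X^\circ$ is the centre of a disc as in Lemma 2.1.2. By that lemma and the continuity of $f$, such a point would be sent into $Y$. Hence $X^\circ=X$ and $f_*=\phi$. ∎

**Corollary 6.1.2.** *For pointed hyperbolic curves, every isomorphism $\mathfrak g(X,x)\to\mathfrak g(Y,y)$ of Lie algebras with real mixed Hodge structure is induced by a unique isomorphism $(X,x)\to(Y,y)$.*

*Proof.* Apply Theorem 6.1.1 to the isomorphism and to its inverse. ∎

**Remark 6.1.3.** The metabelian quotient cannot be replaced by the abelian one, since multiplication by any nonzero real number is a Hodge automorphism of $H_1(Y,\mathbb R)$. For the same reason the theorem fails when $Y$ is $\mathbb G_m$ or an elliptic curve.

### 6.2 Hodge correlators determine the curve

Let $(C,S^*,s_0,v_0)$ and $(C',S'^*,s'_0,v'_0)$ be data as in Section 2.2, with $C\setminus S^*$ and $C'\setminus S'^*$ hyperbolic.

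**Corollary 6.2.1.** *Suppose given a bijection $S^*\to S'^*$ and an isomorphism of real Hodge structures $H_1(C,\mathbb R)\to H_1(C',\mathbb R)$ preserving the intersection forms. If they identify all Hodge correlators, then they are induced by a unique isomorphism $C\to C'$ sending $s_0$ to $s_0'$.*

*Proof.* The given maps define an isomorphism of the free Lie algebras of Section 2.2. It intertwines the Green operators and sends $X_{s_0}$ to $X_{s'_0}$. By Theorem 2.2.1, it is the associated graded of a Hodge isomorphism

$$\mathfrak g(C\setminus S,v_0)\to\mathfrak g(C'\setminus S',v_0').$$

A mixed Hodge substructure is determined by its associated graded. So this isomorphism matches the ideals generated by the loops around $s_0$ and $s_0'$. The quotients are $\mathfrak g(C\setminus S^*,s_0)$ and $\mathfrak g(C'\setminus S'^*,s'_0)$. Apply Corollary 6.1.2. ∎

Fix the genus $g$ and $n=|S^*|$. Choose an orthonormal basis of $\Omega_C$ and a numbering of $S^*$. The Hodge correlators of words of length at most $N$ then form a vector in a finite-dimensional representation of the compact group $U(g)\times\mathfrak S_n$. An *invariant* of the data is the value on this vector of an invariant real polynomial, for some $N$.

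**Corollary 6.2.2.** *If all invariants of the two sets of data agree, then $(C,S^*,s_0)\cong(C',S'^*,s'_0)$.*

*Proof.* Invariant polynomials separate the orbits of a compact group. So for each $N$, the group elements matching the correlators of length at most $N$ form a nonempty compact set. These sets decrease with $N$, and hence they have a common element. Apply Corollary 6.2.1. ∎

### 6.3 Finite truncations

**Proposition 6.3.1.** *Given $(X,x)$ and $(Y,y)$ as in Theorem 6.1.1, there is an $N$ such that every surjective Hodge morphism $\mathfrak m_X/W_{-N}\to\mathfrak m_Y/W_{-N}$ is induced by a unique morphism $(X,x)\to(Y,y)$.*

*Proof.* For $N\ge3$, let $M_N$ be the real algebraic set of all Hodge morphisms $\mathfrak m_X/W_{-N}\to\mathfrak m_Y/W_{-N}$. Deligne's splitting is functorial and compatible with brackets. It identifies the complexified Lie algebras with their associated graded algebras, which are generated in weights $-1$ and $-2$.

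So an element of $M_3$ has at most one lift to $M_N$, and the lift is given by polynomial formulas. The conditions that these formulas define a homomorphism, and that this homomorphism is real, are also polynomial.

Hence the $M_N$ form a decreasing sequence of Zariski closed subsets of $M_3$, which stabilizes. For large $N$, every element of $M_N$ therefore lifts to a Hodge morphism $\mathfrak m_X\to\mathfrak m_Y$. Surjectivity is detected on $H_1$, so Theorem 6.1.1 applies. ∎
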